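# Cassels' problem with the optimal power of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every irrational $\alpha$, and every $\beta$ outside a set of Hausdorff dimension at most $1-c$,
$$\liminf_{n\to\infty}\, n\log n\,\|n\alpha-\gamma\|\,\|n\beta-\delta\|\le C\qquad\text{for all }\gamma,\delta\in\mathbb R,$$
where $C,c>0$ are absolute constants. The best previous result that is uniform in both shifts, due to Gorodnik and Vishe, has a small power of $\log\log\log\log\log n$ in place of $\log n$. We also show that for almost every $(\alpha,\beta)$ our rate is optimal up to a factor $\log\log n$.

## 1. Introduction

Let $\|\cdot\|$ be the distance to the nearest integer. For real $\alpha,\beta$ put
$$\Pi_n(\gamma,\delta)=|n|\,\|n\alpha-\gamma\|\,\|n\beta-\delta\|.$$
Littlewood's conjecture says that $\liminf\Pi_n(0,0)=0$. Cassels [Ca, p. 307] asked whether some pair $(\alpha,\beta)$ satisfies $\liminf_{|n|\to\infty}\Pi_n(\gamma,\delta)=0$ for *all* shifts $\gamma,\delta$.

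### Known results

Shapira [Sh] proved that almost every pair has this property. Gorodnik and Vishe [GV] obtained a rate: for some $\kappa>0$ and almost every pair,
$$\liminf_{|n|\to\infty}\,(\log\log\log\log\log |n|)^{\kappa}\,\Pi_n(\gamma,\delta)=0\qquad\text{for all }\gamma,\delta .$$
To my knowledge this has not been improved; see the recent accounts in [HSSZ] and [AGVY]. Exceptional pairs do exist. They include all pairs with $1,\alpha,\beta$ linearly dependent over $\mathbb Q$ [Sh], and some independent ones [Mo].

Much better rates are known if $\gamma$ is fixed before $\beta$ is chosen. Let $q_k$ be the continued fraction denominators of $\alpha$, and suppose that $\log q_k=O(k)$. For each fixed $\gamma$, Chow and Technau [CT] proved that almost every $\beta$ satisfies, for all $\delta$,
$$\Pi_n(\gamma,\delta)<(\log\log n)^{3+\varepsilon}/\log n\quad\text{infinitely often.}$$
Here "almost every" may refer to any measure with polynomial Fourier decay. Stefanescu [St] lowered the exponent $3$ to $2$. Hauke, Shubin, Stefanescu and Zafeiropoulos [HSSZ] reached $O(1/\log n)$. These proofs use a lacunary sequence built from $\gamma$, and Chow and Technau single out uniformity in both shifts as the challenge that their method seems unable to overcome.

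### New results

From now on $n$ is a positive integer, and $C,c$ denote positive absolute constants.

**Theorem 1.** For every irrational $\alpha$ there is a set $\mathcal E_\alpha\subset\mathbb R$ with $\dim_H\mathcal E_\alpha\le1-c$ such that, for every $\beta\notin\mathcal E_\alpha$,
$$\liminf_{n\to\infty}\,(\log n)\,\Pi_n(\gamma,\delta)\le C\qquad\text{for all }\gamma,\delta\in\mathbb R .$$
More precisely, for all $k\ge k_0(\alpha,\beta)$ and all $\gamma,\delta$, some $n\in[q_k,q_k^2]$ satisfies $\Pi_n(\gamma,\delta)\le C/\log n$.

In particular, the conclusion holds for almost every $\beta$, and for a set of badly approximable $\beta$ of Hausdorff dimension $1$. For rational $\alpha$ it fails for every $\beta$, by [Sh].

**Theorem 2.**

(a) For all $(\alpha,\beta)$ outside a set of Hausdorff dimension at most $2-c$, and all $N\ge N_0(\alpha,\beta)$,
$$\sup_{\gamma,\delta}\ \min_{N\le n\le N^4}\Pi_n(\gamma,\delta)\le \frac C{\log N}.$$

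(b) Let $\alpha$ be irrational and not Liouville. Let $\mu$ be a probability measure on $[0,1]$ with $\hat\mu(\xi)=O(|\xi|^{-\tau})$ for some $\tau>0$. Then $\sup_{\gamma,\delta}\liminf_n(\log n)\Pi_n(\gamma,\delta)<\infty$ for $\mu$-almost every $\beta$.

**Theorem 3.** For almost every $(\alpha,\beta)$ there are $\gamma,\delta$ such that
$$\liminf_{n\to\infty}\,(\log n)(\log\log n)\,\Pi_n(\gamma,\delta)\ge c .$$

Thus, for almost every pair, the statement "$\liminf(\log n)^\lambda\Pi_n(\gamma,\delta)=0$ for all $\gamma,\delta$" is true for $\lambda<1$ and false for $\lambda>1$. I do not know whether the factor $\log\log n$ in Theorem 3 can be removed.

There is also a consequence for the homogeneous problem. Let $\mathrm{Mad}^\lambda$ be the set of pairs with $\liminf(\log n)^\lambda\Pi_n(0,0)>0$. Badziahin and Velani [BV] conjectured that it is empty for $\lambda<1$. Its dimension is $0$ for $\lambda=0$ [EKL] and $2$ for $\lambda>1$ [Ba]. Theorem 2(a) gives
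$$\dim_H\mathrm{Mad}^\lambda\le2-c\qquad(\lambda<1).$$
So $\lambda=1$ is the threshold for full dimension.

Theorems 1 and 2 follow from a covering theorem for random lattices. Let $X$ be the space of unimodular lattices in $\mathbb R^3$, with Haar probability measure $m$. A *grid over* $\Lambda\in X$ is a translate $\Lambda+v$. Put
$$d(s,t)=\operatorname{diag}(e^s,e^{-s-t},e^t),\qquad H(\ell,\varepsilon)=\bigcup_{|s|,|t|\le\ell}d(s,t)\big([1,2]\times[1,2]\times[-\varepsilon,\varepsilon]\big).$$
Every $(x,y,z)\in H(\ell,\varepsilon)$ satisfies $|xyz|\le4\varepsilon$ and $e^{-\ell}\le x\le2e^\ell$.

**Theorem 4.** There are absolute constants $C_0,c_0>0$ such that the following holds for all large $\ell$. For all $\Lambda$ outside a set of measure at most $e^{-c_0\ell}$, every grid over $\Lambda$ meets $H(\ell,C_0/\ell)$.

### The method

The shear $u_r(x,y,z)=(x,y,z+rx)$ commutes with $d(s,s)$. We use this in §§3–5 to show that, for a typical lattice and for *every* grid $\Gamma$ over it, only an exponentially small set of $r$ lets $u_r\Gamma$ avoid $H(\ell,48/\ell)$.

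The exponent obtained is far too small for a union bound over the $e^{O(\ell)}$ relevant shifts. In §6 we show that it can be gained again each time $\ell$ is doubled. After boundedly many doublings, the set of uncovered shifts is too small to be nonempty.

The use of a diagonal direction commuting with a root group goes back to Katok and Spatzier [KS]. The doubling argument was suggested by the "non-resonance implies invariance" principle of Brown, Rodriguez Hertz and Wang [BRW] and by Tao's entropy decrement argument [Ta]. No result from those papers is used. Theorem 3 is proved by the method of Peres and Schlag [PS].

## 2. Preliminaries

We write $|\cdot|$ for Lebesgue measure, and for the Euclidean norm of a vector or matrix. Put $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\int f(p)e(-\xi\cdot p)\,dp$. Implied constants are absolute unless indicated, and $\ell$ is a sufficiently large real number. Sets defined by quantifying over a shift are analytic or coanalytic, hence measurable.

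Let $G=\mathrm{SL}_3(\mathbb R)$ and $B_\rho=\{g\in G:|g^{\pm1}-I|<\rho\}$. For small $\sigma$, fix a smooth symmetric probability density $\chi_\sigma$ on $G$, supported in $B_\sigma$, whose derivatives of order $j$ have $L^1$ norm $O_j(\sigma^{-j})$. Write $\chi_\sigma*F(\Lambda)=\int F(g\Lambda)\chi_\sigma(g)\,dg$.

We use the following standard results.

**(F1)** (Siegel [Si], Rogers [Ro].) For integrable Borel $f\ge0$ on $\mathbb R^3$, put $\tilde f(\Lambda)=\sum_{\xi\in\Lambda\setminus0}f(\xi)$. Then $\tilde f$ has mean $\int f$ and variance $O(\int f^2)$. The mean number of ordered linearly independent pairs of vectors of $\Lambda$ in a Borel set $E$ is $|E|^2$.

**(F2)** Passing to the dual lattice $\Lambda^*$ preserves $m$. The lattices with a nonzero vector of length at most $\rho$ have measure $O(\rho^3)$. Those with no basis of vectors of length at most $R$ have measure $O(R^{-3})$. These bounds follow from (F1) and Mahler's transference theorem [Ca].

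**(F3)** (Exponential mixing [KM1, §2.4].) There are $\eta>0$ and an $L^2$ Sobolev norm $\mathcal S$ such that, for smooth $F_1,F_2$ on $X$ of mean zero and $\tau\ge0$,
$$\Big|\int F_1(d(\tau,\tau)\Lambda)F_2(\Lambda)\,dm\Big|\ll e^{-\eta\tau}\mathcal S(F_1)\mathcal S(F_2).$$

**(F4)** (Expanding horospheres [KM1, KM2].) Put $D_T=\operatorname{diag}(e^{-T},e^{-T},e^{2T})$ and $n_\theta(x,y,z)=(x,y,z+\theta_1x+\theta_2y)$. There are $\eta>0$ and $j$ such that, for $F\in C_c^\infty(X)$ and $T\ge0$,
$$\int_{\mathbb T^2}F(D_Tn_\theta\mathbb Z^3)\,d\theta=\int F\,dm+O(e^{-\eta T}\|F\|_{C^j}).$$

**(F5)** (M. Riesz.) Indicators of axis-parallel boxes are uniformly bounded Fourier multipliers on $L^4(\mathbb R^3)$.

We also need three elementary facts. Put
$$\Delta(\ell,\varepsilon)=\{|x|\le\tfrac12e^{-\ell},\ |y|\le\tfrac12e^{-2\ell},\ |z|\le\varepsilon e^{-\ell}\}.$$
Then
$$d(s,t)\,u_r\,d(s,t)^{-1}=u_{e^{t-s}r},\tag{1}$$
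$$u_rH(\ell,\varepsilon)\subset H(\ell,3\varepsilon)\quad\text{if }|r|\le\varepsilon e^{-2\ell},\tag{2}$$
$$H(\ell,\varepsilon)+\Delta(\ell,\varepsilon)\subset H(\ell+2,8\varepsilon).\tag{3}$$
Here (1) is a direct computation and (2) follows from it. For (3), a point of the left side has the form $d(s,t)(x,y,z)$ with $|s|,|t|\le\ell$, $x,y\in[\frac12,\frac52]$ and $|z|\le2\varepsilon$. Rescale $x$ and $y$ into $[1,2]$ by factors in $\{\frac12,1,2\}$, and compensate in $z$.

## 3. Sampling on a random lattice

We first show that a function with small Fourier transform stays uncorrelated with *all* characters when it is restricted to a random lattice.

Fix a smooth probability density $\phi$ on the $3\times3$ matrices, supported in $|A-I|\le1/100$. Let $\nu$ be the law of $(\det A)^{1/3}$. It is supported in $[0.99,1.01]$.

**Lemma 5.** Let $R\ge2$. Let $F$ be a Borel function supported in an axis-parallel box of volume $8R^3$ centred at $0$, with $|F|\le1$ and $\|\hat F\|_4^4\le R^6$. For a lattice $L$ put
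$$S(L)=\sup_{v\in\mathbb R^3}\Big|\sum_{\xi\in L}F(\xi)e(\xi\cdot v)\Big|.$$
Then $\iint S(\lambda\Lambda)\,d\nu(\lambda)\,dm(\Lambda)\ll R^{3-1/8}$.

*Proof.* Since $m$ is $G$-invariant, we may assume that the box is $\mathcal C=[-R,R]^3$. For the same reason, the integral equals $\iint S(A\Lambda)\phi(A)\,dA\,dm$.

We have $S(A\Lambda)\le\#(\Lambda\cap2\mathcal C)$. By (F1), (F2) and Cauchy–Schwarz, lattices with no basis of vectors of length at most $R^{1/2}$ contribute $O(R^{3-3/4})$. So fix a lattice $\Lambda$ that has such a basis. Then $\#(\Lambda\cap3\mathcal C)\ll R^3$.

For a matrix $B$ with columns $b_1,b_2,b_3$, put
$$\Phi(B)=F(b_1)F(b_2)\overline{F(b_3)F(b_1+b_2-b_3)} .$$
Squaring the exponential sum and applying Cauchy–Schwarz gives
$$S(A\Lambda)^4\le\Big(\sum_{\zeta\in A\Lambda\cap2\mathcal C}\Big|\sum_{\xi\in A\Lambda}F(\xi)F(\zeta-\xi)\Big|\Big)^2\ll R^3\sum_M\Phi(AM).$$
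Here $M$ runs over the $O(R^9)$ matrices with columns in $\Lambda\cap2\mathcal C$.

Only $O(R^{17/2})$ of these matrices have $|\det M|\le R^{5/2}$. To see this, attach a fundamental parallelepiped of diameter $O(R^{1/2})$ to each column. The count is then at most the volume of $\{B\in(5\mathcal C)^3:|\det B|\ll R^{5/2}\}$. Integrating first in $b_3$ bounds this volume by
$$O(R^{9/2})\iint_{(5\mathcal C)^2}|b_1\times b_2|^{-1}\,db_1\,db_2\ll R^{17/2}.$$

For every other $M$, write
$$\int\Phi(AM)\phi(A)\,dA=|\det M|^{-3}\int\Phi(B)\phi(BM^{-1})\,dB .$$
By Fourier inversion, $\phi(BM^{-1})$ is a superposition of characters $e(\theta_1\cdot b_1+\theta_2\cdot b_2-\theta_3\cdot b_3)$ of total mass $\|\hat\phi\|_1\ll1$. Put $F_i(b)=F(b)e(\theta_i\cdot b)$. The integral of $\Phi$ against one such character is $\langle F_1*F_2,F_3*F\rangle$. By Plancherel and Hölder, its modulus is at most $\|\hat F\|_4^4\le R^6$. So each such $M$ contributes $O(R^{-3/2})$.

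Hence $\int S(A\Lambda)^4\phi(A)\,dA\ll R^{12-1/2}$, and Hölder's inequality finishes the proof. ∎

## 4. One patch, all shifts

Throughout §§4–5, put
$$W=\ell^{1200},\qquad w=\tfrac1{16}\log\ell .$$
Let $\Omega$ be the union of the disjoint boxes
$$d(s,t)\big([1,2]\times[1,2]\times[1/\ell,2/\ell]\big),\qquad s,t\in2\mathbb Z\cap[-w,w].$$
Then $\Omega\subset H(w,2/\ell)$ and $|\Omega|\asymp(\log\ell)^2/\ell$.

**Lemma 6.** There is an absolute $\kappa_0>0$ with the following property. Let $U\subset[-W,W]$ be a Borel set with $|U|\ge W/\ell$. Then, for all $\Lambda$ outside a set of measure $O(\ell^{-1/4})$, every grid $\Gamma$ over $\Lambda$ satisfies
$$|\{r\in U:u_r\Gamma\cap\Omega\ne\emptyset\}|\ge\kappa_0\frac{(\log\ell)^2}{\ell}|U|.$$

*Proof.* **Step 1: counting with multiplicity.** Fix a smooth function $f_0$ supported in $[1.1,1.9]^3$, with $0\le f_0\le\frac12$ and $\kappa_1:=\int f_0>0$. Each box of $\Omega$ is $D[1,2]^3$ for a diagonal matrix $D$ with diagonal entries at least $\ell^{-2}$. Let $f$ be the sum of the functions $f_0\circ D^{-1}$. Then
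$$\int f=\kappa_1|\Omega|,\qquad |\hat f(\xi)|\ll_j(1+|\xi|/\ell^2)^{-j}\quad\text{for every }j.$$
Also $\lambda^{-3}f(p/\lambda)\le1_\Omega(p)$ for $\lambda\in[0.99,1.01]$.

Put $h(p)=\int_Uf(u_rp)\,dr$. On $\Omega$ we have $x\ge\ell^{-1/16}$ and $0<z\le2\ell^{-15/16}$. Hence $0\le h\le1$, and $\|h\|_4^4\le\int h\le2W$. By Poisson summation, for every $v$,
$$\int_U\#\big(u_r(\Lambda+v)\cap\Omega\big)\,dr\ge\kappa_1|\Omega||U|-\mathcal R(\Lambda),\tag{4}$$
where
$$\mathcal R(\Lambda)=\int\sup_v\Big|\sum_{\xi\in\lambda\Lambda^*\setminus0}\hat h(\xi)e(\xi\cdot v)\Big|\,d\nu(\lambda),\qquad \hat h(\xi)=\int_U\hat f(\xi_1-r\xi_3,\xi_2,\xi_3)\,dr .$$

Let
$$\mathcal D=\{|\xi_1|\le2W\ell^{10},\ |\xi_2|\le\ell^{10},\ \ell^{-10}\le|\xi_3|\le\ell^{10}\}.$$
If $\xi\notin\mathcal D$, the argument of $\hat f$ above has either length greater than $\ell^{10}$ or third coordinate of modulus less than $\ell^{-10}$. Therefore $\int_{\mathcal D^c}|\hat h|\ll W\ell^{-6}$. By (F1), these frequencies contribute $O(W\ell^{-6})$ to $\int\mathcal R\,dm$.

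On $\mathcal D$ we have $|\hat h|\ll\ell^2/|\xi_3|\le\ell^{12}$. By (F5), Lemma 5 applies to $F=\ell^{-13}\hat h1_{\mathcal D}$ with $R^3=2W\ell^{30}$. So these frequencies contribute $O(\ell^{43}W^{23/24})=O(W\ell^{-7})$.

By Markov's inequality, outside a set of measure $O(\ell^{-3})$,
$$\mathcal R(\Lambda)\le W\ell^{-3}\le\ell^{-2}|U|.\tag{5}$$

**Step 2: bounding the multiplicity in terms of the lattice alone.** A line meets at most two boxes of $\Omega$. Indeed, suppose that $p',p,p''$ lie in distinct boxes, and that $p$ lies on the segment $p'p''$, at least as close to $p'$ as to $p''$. All coordinates are positive, so $p_i\ge p_i'/2$ for each $i$. But the boxes of $p$ and $p'$ differ by some $d(s,t)\ne I$ with $s,t\in2\mathbb Z$. So $p_i\le2e^{-2}p_i'<p_i'/2$ for some $i$, a contradiction.

Fix a positive integer $K$ with $8K^{-2}\le\kappa_1/2$. Put $\psi=K\sum_B1_{(B-B)/K}$, where $B$ runs over the boxes of $\Omega$. Then $\int\psi\le\kappa_1|\Omega|/2$. Let $\Psi(\Lambda)$ be the number of ordered linearly independent pairs of vectors of $\Lambda$ in
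$$E=\{|x|\le2\ell^{1/16},\ |y|\le2\ell^{1/8},\ |z|\le2\ell^{-15/16}\}\supset\Omega-\Omega .$$
We claim that every grid $\Gamma$ over $\Lambda$ satisfies
$$\#(\Gamma\cap\Omega)\le2K\,1_{\{\Gamma\cap\Omega\ne\emptyset\}}+\tilde\psi(\Lambda)+\Psi(\Lambda).\tag{6}$$

Suppose that $\Gamma\cap\Omega$ consists of $k$ points, not all on a line. Their differences from one fixed point, taken with both signs, give $\Psi(\Lambda)\ge2(k-1)\ge k$.

Otherwise $\Gamma\cap\Omega$ lies on a line, hence in at most two boxes. Its points in one box $B$ form a progression $p,p+\xi,\dots,p+(k-1)\xi$ with $\xi\in\Lambda$. Then $j\xi\in(B-B)/K$ for $1\le j\le(k-1)/K$. So
$$k\le K+K\,\#\big((\Lambda\setminus0)\cap(B-B)/K\big).$$
This proves (6).

**Step 3: averaging.** By (F1), $\int\Psi\,dm=|E|^2\ll\ell^{-3/2}$. So, outside a set of measure $O(\ell^{-1/4})$,
$$\int_U\Psi(u_r\Lambda)\,dr\le\ell^{-5/4}|U|.\tag{7}$$

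Next, $\int_U\tilde\psi(u_r\Lambda)\,dr=\tilde h_1(\Lambda)$, where $h_1=\int_U\psi\circ u_r\,dr$. Since $\psi\ll(\log\ell)^21_E$, we have $h_1\ll(\log\ell)^2\min(W,1/|x|)$. As $u_r$ preserves volume and the coordinate $x$,
$$\int h_1^2\ll(\log\ell)^4\,|U|\int_E\min(W,1/|x|)\ll W.$$
By (F1) and Chebyshev's inequality, outside a set of measure $O(\ell^6/W)$,
$$\int_U\tilde\psi(u_r\Lambda)\,dr\le\tfrac12\kappa_1|\Omega||U|+\ell^{-2}|U|.\tag{8}$$

Apply (6) to $u_r\Gamma$, integrate over $U$, and use (4), (5), (7) and (8). This gives
$$2K\,|\{r\in U:u_r\Gamma\cap\Omega\neq\emptyset\}|\ge\big(\tfrac12\kappa_1|\Omega|-2\ell^{-2}-\ell^{-5/4}\big)|U|,$$
which proves the lemma. ∎

## 5. Many patches

The next lemma bounds the probability that a diagonal orbit stays in a small set. It combines the expander walk estimate of [AKS] with shadowing. Put $\rho=W^{-3}$.

**Lemma 7.** There is an absolute $A\ge1$ such that the following holds with $\tau=A\log\ell$ and $a=d(\tau,\tau)$. If $Z\subset X$ is measurable, $m(B_\rho Z)\le\ell^{-1/5}$ and $J\le\ell$, then
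$$m\{\Lambda:a^k\Lambda\in Z\text{ for }0\le k\le J\}\le\ell^{-J/6}.$$

*Proof.* Put $\sigma=\rho\ell^{-2}$. Let $\Lambda_0$ have law $m$, and set $\Lambda_{k+1}=g_k'ag_k\Lambda_k$. Here the $g_k,g_k'$ have density $\chi_\sigma$, and are independent of each other and of $\Lambda_0$.

By (F3), the transition operator $\mathcal T$ has norm $\ll\sigma^{-O(1)}e^{-\eta\tau}$ on the functions of mean zero in $L^2(m)$. Choose $A$ so that this norm is at most $1/\ell$. With $Z'=B_\rho Z$, the operator $1_{Z'}\mathcal T1_{Z'}$ then has norm at most $m(Z')+1/\ell\le\ell^{-1/6}$. Hence
$$\mathbb P(\Lambda_0,\dots,\Lambda_J\in Z')\le\ell^{-J/6}.\tag{9}$$

We now find a true orbit close to this random one. Put $g'_{-1}=I$ and $\Lambda_k'=(g'_{k-1})^{-1}\Lambda_k$. Then $\Lambda'_{k+1}=ah_k\Lambda'_k$, where $h_k=g_kg'_{k-1}=I+O(\sigma)$. Consider the groups
$$\mathsf N=\{I+\theta_1E_{12}+\theta_2E_{32}:\theta\in\mathbb R^2\},\qquad \mathsf P=\{g\in G:g_{12}=g_{32}=0\}.$$
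The map $g\mapsto a^{-1}ga$ contracts $\mathsf N$ by the factor $e^{-3\tau}$. The map $g\mapsto aga^{-1}$ does not increase $|g-I|$ on $\mathsf P$. Every $g\in G$ near $I$ factors in $\mathsf P\mathsf N$, with both factors $I+O(|g-I|)$.

Set $y_J=I$, and define $p_k\in\mathsf P$ and $y_k\in\mathsf N$ by downward induction from
$$a^{-1}y_{k+1}a\,h_k=p_ky_k .$$
Because of the contraction, $p_k$ and $y_k$ are $I+O(\sigma)$ uniformly in $k$. We have $y_{k+1}\Lambda'_{k+1}=ap_k\,y_k\Lambda_k'$. Therefore
$$y_k\Lambda'_k=z_ka^ky_0\Lambda_0,\qquad\text{where } z_0=I,\quad z_{k+1}=ap_kz_ka^{-1}\in\mathsf P .$$
By induction $z_k=I+O(\ell\sigma)$. So $\Lambda_k\in B_\rho\,a^ky_0\Lambda_0$ for all $k\le J$.

Since $y_0$ is independent of $\Lambda_0$, the lattice $y_0\Lambda_0$ has law $m$. If its orbit stays in $Z$ up to time $J$, then the event in (9) occurs. ∎

Put
$$\Sigma(\varepsilon)=\bigcup_{0\le s\le\ell/2}d(-s,-s)H(w+2,\varepsilon).$$

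**Lemma 8.** There are an absolute $c_1>0$ and a Borel set $X_0\subset X$, with $m(X\setminus X_0)\le e^{-c_1\ell}$, such that every grid $\Gamma$ over a lattice in $X_0$ satisfies
$$|\{r\in[-W,W]:u_r\Gamma\cap\Sigma(16/\ell)=\emptyset\}|\le\ell^{-c_1}W .$$

*Proof.* We cover $[-W,W]$ greedily. The sets that can arise in this process are few enough to be handled all at once.

Let $\Omega_i$ be the closed $i\ell^{-2}$-neighbourhood of $\Omega$, so that $\Omega_0=\Omega$. By (3), $\Omega_3\subset H(w+2,16/\ell)$. For a translate $\Gamma$ of any lattice, put
$$\mathrm{Hit}_i(\Gamma)=\{r\in[-W,W]:u_r\Gamma\cap\Omega_i\ne\emptyset\}.$$
If $g$ is a matrix and $b$ a vector with $|g-I|,|b|\le\rho$, then
$$\mathrm{Hit}_i(\Gamma)\subset\mathrm{Hit}_{i+1}(g\Gamma+b)\qquad(i=0,1,2).\tag{10}$$
This is because the relevant point of $u_r\Gamma$ moves by $O(W^2\ell\rho)$.

**A finite family.** Call $\Lambda$ *tame* if it has a basis of vectors of length at most $\ell$. A grid over a tame lattice is $M\mathbb Z^3+v$ with $|M|,|v|\ll\ell$ and $|M^{-1}|\ll\ell^2$. Round the twelve entries of $M$ and $v$ to multiples of $W^{-4}$, and take $\mathrm{Hit}_2$ of the result. Applying (10) in both directions, we obtain a family $\mathcal F$ of at most $W^{50}$ Borel sets with the following property:

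> for every grid $\Gamma$ over a tame lattice, some $F\in\mathcal F$ satisfies $\mathrm{Hit}_1(\Gamma)\subset F\subset\mathrm{Hit}_3(\Gamma)$.

We include $\emptyset$ in $\mathcal F$.

**The set $X_0$.** Put $\omega=\kappa_0(\log\ell)^2/\ell$. For $U$ as in Lemma 6, let $Z_U$ be the set of lattices that either are not tame or carry a grid $\Gamma$ with $|U\cap\mathrm{Hit}_1(\Gamma)|<\omega|U|$.

By (10), a lattice in $B_\rho Z_U$ either has no basis of vectors of length at most $\ell/2$ or is exceptional in Lemma 6. So $m(B_\rho Z_U)\le\ell^{-1/5}$. With $J=\lfloor\ell/(2\tau)\rfloor$, Lemma 7 gives
$$m\{\Lambda:a^k\Lambda\in Z_U\text{ for }0\le k\le J\}\le e^{-\ell/(13A)}.\tag{11}$$

Let $j_0=\lfloor\theta\ell/\log\ell\rfloor$, where $\theta>0$ is an absolute constant so small that $W^{50j_0}\le e^{\ell/(26A)}$. Let $\mathcal U$ be the family of those sets
$$[-W,W]\setminus(F_1\cup\dots\cup F_{j_0}),\qquad F_i\in\mathcal F,$$
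that have measure at least $W/\ell$. Remove from $X$ the sets in (11) for all $U\in\mathcal U$. Their union has measure at most $e^{-\ell/(26A)}$. Let $X_0$ be a Borel subset of full measure in what remains.

**The greedy covering.** Let $\Gamma$ be a grid over $\Lambda\in X_0$, and put $U_0=[-W,W]$. Suppose that $j<j_0$ and $|U_j|\ge W/\ell$. Then $U_j\in\mathcal U$, so $a^k\Lambda\notin Z_{U_j}$ for some $0\le k\le J$. Choose $F\in\mathcal F$ with $\mathrm{Hit}_1(a^k\Gamma)\subset F\subset\mathrm{Hit}_3(a^k\Gamma)$, and put $U_{j+1}=U_j\setminus F$. Then $|U_{j+1}|\le(1-\omega)|U_j|$.

Since $a$ commutes with $u_r$, for each removed $r$ the grid $u_r\Gamma$ meets $a^{-k}\Omega_3\subset\Sigma(16/\ell)$. When the process stops, the remaining set has measure at most
$$\max\big(W/\ell,\ 2We^{-\omega j_0}\big).$$
As $\omega j_0\gg\log\ell$, this proves the lemma. ∎

Iterating over about $\ell/\log\ell$ scales makes the saving exponential.

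**Proposition 9.** There are an absolute $c_2>0$ and a Borel set $X_1\subset X$, with $m(X\setminus X_1)\le e^{-c_2\ell}$, such that for every $\Lambda\in X$ and every grid $\Gamma$ over $\Lambda$,
$$|\{r\in[0,1]:u_r\Lambda\in X_1,\ u_r\Gamma\cap H(\ell,48/\ell)=\emptyset\}|\le e^{-c_2\ell}.$$

*Proof.* Put
$$M=\lceil W^2\rceil,\qquad b=d(0,\log M),\qquad J=\Big\lfloor\frac{\ell}{4\log M}\Big\rfloor,\qquad X_1=\bigcap_{k=0}^Jb^{-k}X_0 .$$
Then $m(X\setminus X_1)\le\ell e^{-c_1\ell}$. Also $bu_rb^{-1}=u_{Mr}$, and $b^{-k}\Sigma(48/\ell)\subset H(\ell,48/\ell)$ for $0\le k\le J$.

Let $Y$ be the set of $r\in[0,W)$ satisfying the two conditions in the statement. At level $k$, divide $[0,W)$ into $M^k$ equal intervals. Suppose that an interval $I$ of level $k<J$ contains a point $r_0\in Y$. Lemma 8, applied to $b^ku_{r_0}\Gamma$, shows that
$$I'=\{r\in I:b^ku_r\Gamma\cap\Sigma(16/\ell)=\emptyset\}$$
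has measure at most $\ell^{-c_1}|I|$.

By (2), $u_t\Sigma(16/\ell)\subset\Sigma(48/\ell)$ for $|t|\le W/M$. So every subinterval of $I$ of level $k+1$ that meets $Y$ lies entirely in $I'$. Hence at most a proportion $\ell^{-c_1}$ of these subintervals meet $Y$.

It follows that $|Y|\le W\ell^{-c_1J}$. Since $J\log\ell\gg\ell$, the proposition follows. ∎

## 6. Doubling: proof of Theorem 4

For compact $S\subset\mathbb R^3$, let $V(\Lambda,S)$ be the measure of
$$\{v\in\mathbb R^3/\Lambda:(\Lambda+v)\cap S=\emptyset\}.$$
Then $V(g\Lambda,gS)=V(\Lambda,S)$ for $g\in G$. Say that a property holds *typically* if, for some $\eta>0$ and all large $\ell$, it fails on a set of lattices of measure at most $e^{-\eta\ell}$. Consider the statement

> $\mathcal P(\kappa)$: there is $C\ge48$ such that typically $V(\Lambda,H(\ell,C/\ell))\le e^{-\kappa\ell}$.

The statement $\mathcal P(0)$ is trivial.

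**Lemma 10.** $\mathcal P(\kappa)$ implies $\mathcal P(\kappa+c_2/5)$.

*Proof.* Put $\varepsilon=C/\ell$ and $\Delta=\Delta(\ell,\varepsilon)$. Define
$$g=d(\ell,\ell),\qquad b=d(-\ell,\ell),\qquad H'=H(2\ell+2,24\varepsilon),$$
$$S=gH(\ell+2,8\varepsilon)\cup g^{-1}H(\ell+2,8\varepsilon).$$
In the $(s,t)$-plane, $S$ corresponds roughly to the two diagonal quarters of the square defining $H'$. These two quarters reproduce the exponent $\kappa$. A third quarter gives the gain.

**Step 1: the diagonal quarters.** Let $E,E_+,E_-$ be the sets of $v\in\mathbb R^3$ for which $\Lambda+v$ avoids $S$, $gH(\ell,\varepsilon)$ and $g^{-1}H(\ell,\varepsilon)$ respectively. Let $V_\pm$ be the measure of $E_\pm$ modulo $\Lambda$. By $\mathcal P(\kappa)$ and the invariance of $m$, typically $V_\pm\le e^{-\kappa\ell}$.

By (3), $E+g^{\pm1}\Delta\subset E_\pm$. Moreover,
$$g\Delta\supset\{(x,0,z):|x|,|z|\le\varepsilon\},\qquad g^{-1}\Delta\supset\{(0,y,0):|y|\le\varepsilon\}.$$
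Let $\mathcal C$ be any axis-parallel cube of side $\sigma=e^{-c_2\ell/12}<\varepsilon$. By (F2), typically all such cubes inject into $\mathbb R^3/\Lambda$.

Let $P_1$ and $P_2$ be the projections of $E\cap\mathcal C$ to the $y$-axis and to the $xz$-plane. The inclusions above give
$$\sigma^2|P_1|\le|E_+\cap\mathcal C|,\qquad \sigma|P_2|\le|E_-\cap\mathcal C|\le V_- .$$
Hence $|E\cap\mathcal C|\le|P_1||P_2|\le\sigma^{-3}V_-|E_+\cap\mathcal C|$. Averaging over translates of $\mathcal C$, we find that typically
$$V(\Lambda,S)\le\sigma^{-3}V_+V_-\le e^{-(2\kappa-c_2/4)\ell}.\tag{12}$$

**Step 2: the third quarter.** Put $r_0=e^{-2\ell}/\ell$. Suppose that $0\le r\le r_0$ and that $u_r(\Lambda+v)$ avoids $H'$. This has two consequences.

- By (1) and (2), $u_rS\subset H'$. So $v\in E$.
- We have $b^{-1}H(\ell,48/\ell)\subset H'$. So the grid $bu_r(\Lambda+v)=u_{e^{2\ell}r}\,b(\Lambda+v)$ avoids $H(\ell,48/\ell)$.

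Fix $v$, and consider the set of such $r$ that also satisfy $bu_r\Lambda\in X_1$. It is empty unless $v\in E$. By Proposition 9, its measure is at most $e^{-2\ell}e^{-c_2\ell}=r_0\,\ell e^{-c_2\ell}$. Integrating over $v\in\mathbb R^3/\Lambda$ gives
$$\frac1{r_0}\int_0^{r_0}1_{X_1}(bu_r\Lambda)\,V(u_r\Lambda,H')\,dr\le\ell e^{-c_2\ell}\,V(\Lambda,S).$$
By (12), the right side is typically at most $\ell e^{-(2\kappa+3c_2/4)\ell}$.

Now choose $\Lambda$ with law $m$ and, independently, $r$ uniformly in $[0,r_0]$. Then $\Lambda'=u_r\Lambda$ also has law $m$, and typically $b\Lambda'\in X_1$. Markov's inequality in $r$ shows that typically
$$V(\Lambda',H')\le e^{-(2\kappa+c_2/2)\ell}.$$

Put $\ell'=2\ell+2$. For large $\ell$ we have $24\varepsilon\le50C/\ell'$ and $(2\kappa+c_2/2)\ell\ge(\kappa+c_2/5)\ell'$. This proves $\mathcal P(\kappa+c_2/5)$, with constant $50C$. ∎

*Proof of Theorem 4.* The constant $c_2$ does not depend on $\kappa$ or $C$. So finitely many applications of Lemma 10 give $\mathcal P(5)$, with an absolute constant $C$.

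Put $\varepsilon=C/\ell$. Suppose that $\Lambda+v$ avoids $H(\ell+2,8\varepsilon)$. By (3), $\Lambda+v'$ avoids $H(\ell,\varepsilon)$ for every $v'\in v+\Delta(\ell,\varepsilon)$. By (F2), this box typically injects into $\mathbb R^3/\Lambda$, and in that case
$$V(\Lambda,H(\ell,\varepsilon))\ge2\varepsilon e^{-4\ell}>e^{-5\ell}.$$
By $\mathcal P(5)$, typically no such $v$ exists. Renaming $\ell+2$ as $\ell$ gives the theorem with $C_0=9C$. ∎

## 7. Proofs of Theorems 1 and 2

Let $p/q=p_k/q_k$ and $p'/q'=p_{k-1}/q_{k-1}$ be consecutive convergents of an irrational number $\alpha$.

**Proposition 11.** There are absolute constants $C_1,c_3,T_0>0$ with the following property. For all $\alpha$, $k$ and $T\ge T_0$, there is a set $\Theta\subset\mathbb T^2$ such that:

(i) the $e^{-4T}$-neighbourhood of $\Theta$ has measure at most $e^{-c_3T}$;

(ii) if $(q\beta,q'\beta)\notin\Theta$, then for all $\gamma,\delta$ some $n\in[q,qe^{2T}]$ satisfies $\Pi_n(\gamma,\delta)\le C_1/T$.

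*Proof.* Let
$$\Lambda_{\alpha,\beta}=\{(n,\ n\alpha-m_1,\ n\beta-m_2):n,m_1,m_2\in\mathbb Z\}.$$
Writing $(n,m_1)$ in the basis $(q,p),(q',p')$ of $\mathbb Z^2$ gives
$$\operatorname{diag}(q^{-1},q,1)\,\Lambda_{\alpha,\beta}=g\,n_{(q\beta,q'\beta)}\mathbb Z^3,\qquad g=\begin{pmatrix}1&q'/q&0\\ q(q\alpha-p)&q(q'\alpha-p')&0\\0&0&1\end{pmatrix}.$$
The matrix $g$ has determinant $\pm1$ and entries of modulus at most $1$. It preserves $m$ and commutes with $D_T$.

Let $\ell=\eta'T$, where $\eta'>0$ is a small absolute constant, and let $\varepsilon=C_0/\ell$. Let $Z$ be the set of lattices carrying a grid that avoids $H(\ell+2,8\varepsilon)$. Define
$$\Theta=\{\theta\in\mathbb T^2:D_Tn_\theta\mathbb Z^3\in g^{-1}Z\}.$$

If $(q\beta,q'\beta)\notin\Theta$, then the grid $D_T\operatorname{diag}(q^{-1},q,1)\big(\Lambda_{\alpha,\beta}-(0,\gamma,\delta)\big)$ meets $H(\ell+2,8\varepsilon)$. This gives an integer $n$ with
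$$e^{-\ell-2}\le\frac n{qe^T}\le2e^{\ell+2},\qquad\Pi_n(\gamma,\delta)\le32\varepsilon,$$
which proves (ii).

For (i), note that $B_{e^{-6\ell}}H(\ell,\varepsilon)\subset H(\ell+2,8\varepsilon)$ by (3). So Theorem 4 gives $m(B_{e^{-6\ell}}Z)\le e^{-c_0\ell}$. Put $\sigma=e^{-7\ell}$ and
$$F=\chi_\sigma*1_{B_\sigma B_\sigma g^{-1}Z}.$$
Then $F=1$ on $B_\sigma g^{-1}Z$, and $F=0$ outside $g^{-1}B_{e^{-6\ell}}Z$. Also $\|F\|_{C^j}\le e^{O(\ell)}$.

We have $D_Tn_{\theta'}=n_{e^{3T}(\theta'-\theta)}D_Tn_\theta$. So, if $\eta'<1/7$, then $F(D_Tn_{\theta'}\mathbb Z^3)=1$ whenever $\theta'$ is within $e^{-4T}$ of $\Theta$.

The estimate (F4) applies to $F$: exhaust the open set $B_\sigma B_\sigma g^{-1}Z$ by compact sets and use monotone convergence. Hence the neighbourhood in (i) has measure at most $e^{-c_0\ell}+e^{O(\ell)-\eta T}$. Taking $\eta'$ small enough proves (i). ∎

We may assume $c_3\le1$. Put $c_4=c_3/5$.

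*Proof of Theorem 1.* For large $k$, take $T=\frac15\log q$ and put $\mathcal B_k=\{\beta\in\mathbb T:(q\beta,q'\beta)\in\Theta\}$. For $\beta\notin\mathcal B_k$, Proposition 11 gives
$$\sup_{\gamma,\delta}\ \min_{q\le n\le q^{7/5}}\Pi_n(\gamma,\delta)\le\frac{5C_1}{\log q}.\tag{13}$$

Since $\gcd(q,q')=1$, the map $(\beta,t)\mapsto(q\beta,q'\beta+t)$ sends the uniform probability measure on $\mathbb T\times[0,1/q]$ to Haar measure on $\mathbb T^2$. If $\beta$ is within $q^{-2}$ of $\mathcal B_k$, then the image of $(\beta,t)$ is within $3/q<e^{-4T}$ of $\Theta$. So the $q^{-2}$-neighbourhood of $\mathcal B_k$ has measure at most $q^{-c_4}$.

Thus $\mathcal B_k$ is covered by $O(q_k^{2-c_4})$ intervals of length $q_k^{-2}$. As $q_k$ grows at least exponentially, $\limsup_k\mathcal B_k$ has Hausdorff dimension at most $1-c_4/2$. Let $\mathcal E_\alpha$ be its preimage in $\mathbb R$. The theorem follows from (13), with $C=7C_1$. ∎

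*Proof of Theorem 2(a).* Let $\mathcal B(N,K)$ be the set of $(\alpha,\beta)\in\mathbb T^2$ with
$$\sup_{\gamma,\delta}\ \min_{N\le n\le N^3}\Pi_n(\gamma,\delta)>K/\log N .$$
If no $q_k$ lies in $[N,N^2]$, then $\|q\alpha\|<N^{-2}$ for some positive integer $q<N$. Such $\alpha$ have measure at most $2/N$. For all other irrational $\alpha$, use (13) and $|\mathcal B_k|\le q_k^{-c_4}$. By Fubini's theorem, $|\mathcal B(N,5C_1)|\ll N^{-c_4}$.

Moving $(\alpha,\beta)$ by $N^{-7}$ changes $\Pi_n$ by at most $1/N$ when $n\le N^3$. So the $N^{-7}$-neighbourhood of $\mathcal B(N,6C_1)$ lies in $\mathcal B(N,5C_1)$. Hence $\mathcal B(N,6C_1)$ is covered by $O(N^{14-c_4})$ balls of radius $N^{-7}$, and
$$\dim_H\limsup_j\mathcal B(2^j,6C_1)\le2-c_4/7 .$$
For a general large $N$, use a power of $2$ in $[N,2N]$. ∎

*Proof of Theorem 2(b).* Here constants may depend on $\alpha$ and $\mu$. Take $T=\kappa\log q$ with $0<\kappa\le1/8$, and put $\sigma=e^{-4T}\ge q^{-1/2}$.

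Let $h\in\mathbb Z^2\setminus0$ with $|h_1|,|h_2|\le1/\sigma$. The integer $\xi=h_1q+h_2q'$ is nonzero, and $\|\xi\alpha\|\le2q^{-1/2}$. Since $\alpha$ is not Liouville, $|\xi|\gg q^{\omega}$ for some $\omega=\omega(\alpha)>0$. So $|\hat\mu(\xi)|\ll\sigma^2$, provided $\kappa\le\tau\omega/8$.

Testing against the two-dimensional Fejér kernel now shows that the image of $\mu$ under $\beta\mapsto(q\beta,q'\beta)$ gives mass $O(\sigma^2)$ to every ball of radius $\sigma$. By Proposition 11(i), $\Theta$ is covered by $O(e^{-c_3T}\sigma^{-2})$ such balls. Hence
$$\mu\{\beta:(q\beta,q'\beta)\in\Theta\}\ll q_k^{-c_3\kappa}.$$
This is summable over $k$. The Borel–Cantelli lemma and Proposition 11(ii) finish the proof. ∎

## 8. Proof of Theorem 3

For integers $t\ge2$ and $0\le s\le t$, put
$$\varepsilon_t=\frac{\eta}{t\log t},\qquad w_t=\lceil5\log_2t\rceil,\qquad N_{s,t}=\varepsilon_t2^{s+t},$$
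where $\eta>0$ is a small absolute constant chosen below.

**A generic condition.** Consider the pairs $(\alpha,\beta)\in\mathbb T^2$ for which some $h\in\mathbb Z^2\setminus0$ satisfies
$$|h_1|\le2^s,\qquad|h_2|\le2^{t-w_t},\qquad\|h_1\alpha+h_2\beta\|\le1/N_{s,t}.\tag{14}$$
They have measure $O(2^{-w_t}/\varepsilon_t)$, which is summable over $s$ and $t$. So for almost every pair there is a large $t_0$ such that (14) has no solution with $t\ge t_0$, and likewise with $\alpha$ and $\beta$ exchanged. Fix such a pair.

Choose a Schwartz function $\Phi\ge1_{[-3,3]^3}$ whose Fourier transform is supported in $(-1,1)^3$. The dual of $\Lambda_{\alpha,\beta}$ is $\{(h_0-h_1\alpha-h_2\beta,h_1,h_2):h_i\in\mathbb Z\}$. Apply Poisson summation to any translate of $\Phi(x/N_{s,t},\,2^sy,\,2^{t-w_t}z)$. For $t\ge t_0$, only the zero frequency contributes. Therefore every axis-parallel box with half-sides $3N_{s,t}$, $3\cdot2^{-s}$, $3\cdot2^{w_t-t}$ contains
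$$O(\varepsilon_t2^{w_t})\text{ points of }\Lambda_{\alpha,\beta}.\tag{15}$$

**The shifts to avoid.** Let $O_t\subset\mathbb T^2$ be the open set of $(\gamma,\delta)$ for which there are $0\le s\le t$ and $1\le n\le N_{s,t}$ with
$$\|n\alpha-\gamma\|<2^{-s},\qquad\|n\beta-\delta\|<2^{-t},$$
or with these two bounds exchanged. Let $A_t$ be the union of the half-open dyadic squares of side $2^{-t}$ that meet $O_t$. Points of $A_t$ satisfy the same inequalities with the right sides doubled.

Fix $s$, $\gamma$ and an interval of values of $\delta$ of length $2^{w_t-t}$. By (15), the doubled inequalities hold on a proportion $O(\varepsilon_t)$ of this interval. The exchanged inequalities are treated in the same way. So every dyadic square $Q$ of side $2^{w_t-t}$ satisfies $|A_t\cap Q|\ll t\varepsilon_t|Q|$, with an absolute constant. Choose $\eta$ so small that
$$|A_t\cap Q|\le\frac{|Q|}{8w_t}\qquad(t\ge t_0).\tag{16}$$

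**Some shift survives.** Put $S_t=\mathbb T^2$ for $t<t_0$, and $S_t=S_{t-1}\setminus A_t$ for $t\ge t_0$. We prove by induction that
$$|S_t|\ge\Big(1-\frac1{2w_t}\Big)|S_{t-1}|.$$
This is trivial for $t<t_0$. For $t\ge t_0$, we have $w_j\ge w_t/2$ whenever $t-w_t<j<t$. The induction hypothesis therefore gives $|S_{t-1}|\ge|S_{t-w_t}|/4$. The set $S_{t-w_t}$ is a union of dyadic squares of side $2^{w_t-t}$. So (16) gives
$$|A_t\cap S_{t-1}|\le\frac{|S_{t-w_t}|}{8w_t}\le\frac{|S_{t-1}|}{2w_t},$$
which completes the induction.

By compactness there is a point $(\gamma,\delta)\in\bigcap_t\overline{S_t}$. It lies in no $O_t$ with $t\ge t_0$.

Let $n$ be large, and let $y\ge z$ be the two numbers $\|n\alpha-\gamma\|$ and $\|n\beta-\delta\|$. Taking $s=0$ and $t$ large shows that $z>0$. Choose $0\le s\le t$ with $2^{-s-1}\le y<2^{-s}$ and $2^{-t-1}\le z<2^{-t}$.

If $t<t_0$, then $nyz\ge4^{-t_0}n\ge1$. Otherwise $n>N_{s,t}\ge2^{t/2}$, and so
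$$nyz>\frac{\varepsilon_t}4\gg\frac1{\log n\,\log\log n}.\qquad∎$$
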